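\documentclass[a4paper,reqno]{amsart}
\usepackage[text={5.4in,8.3in},centering]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Bl}{\mathrm B}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\USR}{\textup{\textbf{(USR)}}}
\newcommand{\DIV}{\textup{\textbf{(DIV)}}}
\newcommand{\LVB}{\textup{\textbf{(LVB)}}}
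\newcommand{\RFS}{\textup{\textbf{(RFS)}}}
\newcommand{\HOL}{\textup{\textbf{(H)}}}
\newcommand{\Sparse}[1]{\textup{\textbf{Sparse}}$(#1)$}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Localization for typical analytic hulls]{Anderson localization for typical analytic hulls\\ at all Diophantine frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\ZZ^d$ whose potential is obtained by sampling a function on $\TT^\nu$ (the hull) along a Diophantine rotation, a skew shift, or a more general slowly recurrent action; $d$ and $\nu$ are arbitrary. The hull is drawn from a wide class of ensembles, which includes ensembles of analytic and of entire functions. For almost every hull we prove, at strong coupling, Anderson localization with simple spectrum and an asymptotically optimal decay rate, and dynamical localization. One set of hulls serves all Diophantine frequencies and all large couplings. The main tool is a Wegner--Minami type bound for concentrated quasimodes.
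\end{abstract}
\maketitle

\section{Introduction. Statement of the results.}

This paper is concerned with the operators $H=\Delta+gV$ on $\ell^2(\ZZ^d)$ given by
\[
(Hf)(x)=\sum_{y:\,|y-x|=1}f(y)+gV(x)f(x),\qquad V(x)=v(T_\alpha^x\om,\theta).
\]
Here $|x|=\sum_i|x_i|$, the phase $\om$ lies in the torus $\Omega=\TT^\nu$ with Haar probability measure $\PP$, and $T_\alpha$ is an action of $\ZZ^d$ on $\Omega$ depending on a frequency $\alpha$. The \emph{hull} $v(\cdot,\theta)$ is labeled by a point of a probability space $(\Theta,\mu)$. Once $\theta$ is chosen, the potential depends on finitely many parameters.

For rotations with a prescribed Diophantine frequency, the theory of smooth hulls has been developed mainly for $\nu=1$. Sinai \cite{Sin} and Fr\"ohlich, Spencer and Wittwer \cite{FSW} proved localization for cosine-like hulls, and Eliasson \cite{El} obtained pure point spectrum for transversal Gevrey hulls. Cao, Shi and Zhang \cite{CSZ} recently proved localization for every non-constant analytic hull on $\TT^1$, every $d$, every Diophantine frequency and all large $g$; see also \cite{WYZ,LWYZ}. For analytic hulls with $\nu\ge2$ there are the theorems of Bourgain, Goldstein and Schlag \cite{BG,BGS01,BGS02,B07} and of Jitomirskaya, Liu and Shi \cite{JLS}. They discard a set of frequencies which has no arithmetic description and depends on the hull and on $g$. They therefore do not give localization at a prescribed frequency.

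Another possibility is to avoid resonances by varying the hull. It was used by Chan \cite{Chan} for $d=\nu=1$ and by Chulaevsky \cite{C12,C14} in all dimensions. The main theorem of \cite{C12} concerns ensembles satisfying a ``local variation bound'', with examples of any finite smoothness. For each large $g$ it gives a set of hulls of measure $1-O(g^{-1/2})$, depending on $g$ and on the dynamics, for which localization holds with a decay rate $c\ln g$. Chulaevsky and Sodin \cite{CS} treated stationary Gaussian hulls whose Fourier amplitudes decay no faster than $\exp(-C|k|^{s})$, where $s<1/(A+1)$ and $A$ is the Diophantine exponent. In both works a value of the hull has to remain uncertain when the values elsewhere are known. As is pointed out in \cite{C12}, this excludes analytic hulls.

We remove this restriction: any exponent $s<\infty$ is allowed. We also show that the good set of hulls can be chosen the same for all large couplings and for all frequencies in a Diophantine class. \textbf{The main result} is Theorem~\ref{thm:main} in Section~\ref{ssec:main}.

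\subsection{Assumptions on the dynamics}

Tori carry the max-distance. Let $\cA$ be a non-empty subset of a torus $\TT^{\nu'}$, possibly a single point. For each $\alpha\in\cA$ let $T_\alpha$ be an action of $\ZZ^d$ on $\Omega$ preserving $\PP$. We impose the conditions of uniformly slow returns and of polynomial divergence from \cite{C12}, now for the whole family. There are $A,C_0\ge1$ such that, for all values of the variables,

\smallskip
\USR: \quad $\dist(T_\alpha^x\om,T_\alpha^y\om)\ge C_0^{-1}|x-y|^{-A}$ \ if $x\ne y$;

\smallskip
\DIV: \quad $\dist(T_\alpha^x\om,T_{\alpha'}^x\om')\le C_0(1+|x|)^A\big(\dist(\om,\om')+\dist(\alpha,\alpha')\big)$.

\smallskip\noindent
The basic examples are the rotations and, for $d=1$, the skew shifts:
\begin{align}
T_\alpha^x\om&=\om+x_1\alpha_1+\dots+x_d\alpha_d, &&\alpha\in(\TT^\nu)^d, \label{eq:rot}\\
T_\alpha\om&=(\om_1+\alpha,\ \om_2+\om_1,\ \dots,\ \om_\nu+\om_{\nu-1}), &&\alpha\in\TT^1. \label{eq:skew}
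\end{align}
In either case $\alpha$ is called \emph{Diophantine} if $\dist(\sum_i x_i\alpha_i,0)\ge C_0^{-1}|x|^{-A}$ for some $A,C_0$ and all $x\in\ZZ^d\setminus\{0\}$.

\subsection{Assumptions on the ensemble of hulls}

The function $v:\Omega\times\Theta\to\RR$ is measurable, and we always assume

\smallskip
\HOL: \emph{For some $\beta\in(0,1]$ the hulls are $\beta$-H\"older, and the norm $\|v(\cdot,\theta)\|_\beta$ (the sup-norm plus the H\"older constant) has finite moments of all orders.}

\smallskip\noindent
In addition we assume \emph{one} of the next two conditions. The first is the local variation bound, in the form in which it is used in \cite{C12}. The second describes a random Fourier series.

\smallskip
\LVB: \emph{There is $A'\ge0$ such that, for all $\alpha$, $\om$ and $L\ge1$, the conditional distribution of $v(\om,\cdot)$ given $\{v(T_\alpha^y\om,\cdot):0<|y|\le L\}$ has a density bounded by $C_0L^{A'}$.}

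\smallskip
\RFS: \emph{For each $\om$, almost surely,
\begin{equation}\label{eq:RFS}
v(\om,\theta)=w(\om)+\sum_{k\in\ZZ^\nu}a_k\big(\theta_k\cos 2\pi k\cdot\om+\theta'_k\sin2\pi k\cdot\om\big).
\end{equation}
Here $w$ is a fixed function. The variables $\theta_k,\theta_k'$ are independent, and are either all uniform on $[-1,1]$ or all standard Gaussian. The amplitudes are square summable, and $a_k\ge C_0^{-1}e^{-|k|^s}$ for some $s\ge1$.}

\smallskip\noindent
To treat both cases at once, put $s=1$ under \LVB\ and $A'=0$ under \RFS.

\subsection{Main results}\label{ssec:main}

Write
\[
\mathcal K(x,y)=\int_\Omega\,\sup_{t\in\RR}\big|\langle \one_x,e^{-itH}\one_y\rangle\big|\,d\PP(\om).
\]

\begin{theorem}\label{thm:main}
Assume \USR, \DIV, \HOL, and either \LVB\ or \RFS. Let $\kappa\in(0,1)$ and $p\ge1$. For every sufficiently large $G$ there is a set $\Theta_\infty(G)\subset\Theta$ of measure at least $1-G^{-p}$ such that the following holds for every $\theta\in\Theta_\infty(G)$, \textbf{every} $g\ge G$ and \textbf{every} $\alpha\in\cA$.
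\begin{enumerate}[\rm (A)]
\item For $\PP$-a.e.\ $\om$ the spectrum of $H$ is pure point and simple, and each eigenfunction $\psi$ satisfies
\[
|\psi(x)|\le C_\psi\, g^{-(1-\kappa)|x|},\qquad x\in\ZZ^d.
\]
\item If $|x-y|\ge g$, then $\mathcal K(x,y)\le \exp(-|x-y|^\zeta)$, where $\zeta=1/(18s(2A+1))$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:analytic}
Let $w$ be real-analytic on $\TT^\nu$, and let $\eps>0$ and $\kappa\in(0,1)$. Define $v$ by \eqref{eq:RFS} with uniformly distributed coefficients and $a_k=\eps e^{-|k|^2}$. Then almost every hull $v$ has the following property. For every $d$, and every rotation \eqref{eq:rot} or skew shift \eqref{eq:skew} with Diophantine frequency, assertions {\rm(A)} and {\rm(B)} hold for all $g\ge g_0$. The threshold $g_0$ depends only on $v$, $\kappa$, $d$ and the Diophantine constants.
\end{cor}

In particular, hulls with this property are dense among the real functions analytic and bounded in any given complex strip. More can be said if a null set of hulls depending on $(\alpha,g)$ is discarded.

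\begin{theorem}\label{thm:fixed}
In the setting of Theorem~\ref{thm:main} there is $c>0$, independent of $G$, such that for each $\alpha\in\cA$, each $g\ge G$ and $\mu$-a.e.\ $\theta\in\Theta_\infty(G)$:
\begin{enumerate}[\rm (A)]
\item the phases at which the conclusion of Theorem~\ref{thm:main}{\rm(A)} fails form a set of Hausdorff dimension at most $\nu-\beta$;
\item $\mathcal K(x,y)\le C(\theta,\alpha,g)\,g^{-c|x-y|}$ for all $x,y$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} contains Theorem~1 of \cite{C12} and Theorem~1 of \cite{CS}; see Section~\ref{sec:examples}. It is remarked in \cite{CS} that simplicity and dynamical localization can also be obtained for the non-analytic hulls considered there, with $\alpha$ and $g$ fixed. We know of no earlier localization theorem for typical analytic hulls on $\TT^\nu$, $\nu\ge2$, at a prescribed Diophantine frequency, either for rotations or for skew shifts. Unlike the one-dimensional-torus result of \cite{CSZ}, ours concerns almost every hull, and it does not decide the question for an explicit one such as $\sum_i\cos2\pi\om_i$.

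\begin{remark}
The decay rate in Theorem~\ref{thm:main} is asymptotically optimal. For an eigenfunction $\psi$ put $S_n=\sup_{x_1\ge n}|\psi(x)|$. The eigenvalue equation gives $S_n\le(2g\|v\|_\infty+4d)S_{n+1}$, so the rate cannot exceed $\ln g+O(1)$.
\end{remark}

\noindent\textbf{\textit{Outline of the proof.}}
\begin{enumerate}
\item An eigenvalue responds to the potential only where the eigenfunction is not negligible. Suppose that in a ball of radius $L$ this region consists of boundedly many balls of radius $L^\gamma$, with $\gamma$ small. Then any site of the region can be isolated from the others by a trigonometric polynomial whose degree is a small power of $L$. Even an ensemble of entire functions has enough freedom in such directions. This gives the Wegner--Minami type bound of Lemma~\ref{lem:Wegner}, the main new step.
\item As in \cite{C12,CS}, a net in the parameter space turns this bound into a deterministic bound on the number of simultaneous resonances. Our net also covers $\alpha$ and $g$, and we count resonant \emph{pairs}, each with its own energy. Averaging along an orbit then bounds the measure of the tunneling phases for all $\alpha$ and $g$ at once.
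\item The concentration needed in (1) comes from the sparseness of singular sites at a smaller scale, which closes the induction. Like the Multi-Scale Analysis of Elgart and Klein \cite{EK}, ours uses no Green functions. The pigeonhole choice of an annulus free of singular sites is a standard device; cf.\ \cite{DK,CSZ}.
\item Spectral localization follows from Schnol's theorem. The idea of deducing simplicity from a Minami-type bound is due to Klein and Molchanov \cite{KM}. For dynamical localization we count eigenfunctions by their location, in the spirit of \cite{GDB}.
\end{enumerate}

\section{Resonances}

\subsection{Balls and scales}

Let $\Bl_L(u)=\{x\in\ZZ^d:|x-u|\le L\}$, so that $\card\Bl_L(u)\le(3L)^d$ for $L\ge1$. Fix $\kappa$ and $p$. Set
\[
\gamma=\frac1{6s(2A+1)},\qquad D=1+\frac{2(\nu+\nu'+1)}\beta,
\]
fix an even integer $J\ge 2D+4+2(p+1)/\kappa$, and set
\[
b=1+J(d+A'+2AJ),\qquad \eta=\frac{\kappa\gamma}{4b}.
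\]
These numbers, and all constants implicit in $O(\cdot)$, do not depend on $G$.

We work with $g\in[G,2G]$; the dyadic intervals are combined in Section~\ref{ssec:SL}. Put
\[
L_*=\lceil G^\eta\rceil,\qquad m=(1-\kappa)\ln(2G),\qquad \Theta_0=\{\theta:\|v(\cdot,\theta)\|_\beta\le L_*\}.
\]
The scales are $L=0$ and \emph{all} integers $L\ge L_*$. We attach to them the numbers
\begin{gather*}
R_0=2(10L_*)^{1/\gamma},\qquad \delta_0=G^{-\kappa/2},\\
r_L=L^\gamma,\qquad R_L=\exp(L^{\gamma/2}),\qquad \delta_L=\exp(-L^{1/2})\qquad(L\ge L_*).
\end{gather*}
Throughout, $G$ is large. Hence $m\ge4$, and any inequality that holds for all large $L$ may be used for $L\ge L_*$. Note that $G\le L^{1/\eta}$ for such $L$. By \HOL\ and Markov's inequality, $\mu(\Theta\setminus\Theta_0)\le G^{-p-1}$.

\subsection{Quasimodes and tunneling}

\begin{definition}\label{def:qm}
Let $L\ge L_*$ and $\delta>0$. A function $\varphi:\ZZ^d\to\RR$ is an \emph{$(L,\delta)$-quasimode} of $H$, with energy $E\in\RR$ and peak $x$, if
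\begin{enumerate}[(i)]
\item $\varphi(x)=\|\varphi\|_\infty=1$ and $\supp\varphi\subset\Bl_L(x)$;
\item $\|(H-E)\varphi\|_1\le\delta$;
\item there are $J$ balls of radius $r_L$ centered in $\Bl_L(x)$, not necessarily distinct, such that the sum of $|\varphi|$ outside their union is at most $e^{-r_L}$.
\end{enumerate}
Quasimodes $\varphi_1,\dots,\varphi_K$ with peaks $x_1,\dots,x_K$ are \emph{separated} if $\varphi_i(x_j)=0$ for $i\ne j$.
\end{definition}

Quasimodes with disjoint supports are separated, but separated quasimodes may overlap.

\begin{definition}
Given $\theta,\alpha,g$, let $\cT(L,\delta)$ be the set of $\om$ for which $H$ has two separated $(L,\delta)$-quasimodes with a common energy and with peaks in $\Bl_{2L}(0)$. The phases in $\cT_L:=\cT(L,\delta_L)$ are called \emph{tunneling} at scale $L$.
\end{definition}

The sets $\cT(L,\delta)$ are closed, because $V(x)$ is continuous in $\om$ and the quasimodes and their energies range over compact sets.

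\begin{lemma}[Wegner--Minami type bound]\label{lem:Wegner}
Let $L\ge L_*$, $\delta>0$ and $1\le K\le J$. Fix $\alpha$, $\om$, $g$, sites $x_1,\dots,x_K\in\Bl_{R_L}(0)$ and energies $E_1,\dots,E_K$. The set of $\theta$ for which $H$ has separated $(L,\delta)$-quasimodes with these peaks and energies has measure at most $\big(e^{L^{1/4}}\delta\big)^K$.
\end{lemma}

The proof uses an elementary fact, proved in the Appendix. Let $\Lambda\subset\ZZ^d$ be finite and $f_1,\dots,f_K\in\RR^\Lambda$. Call a closed set $\cC\subset\RR^\Lambda$ \emph{$\eps$-thin} along $f_1,\dots,f_K$ if
\[
V\in\cC\ \text{ and }\ V+\sum_jt_jf_j\in\cC\quad\Longrightarrow\quad\max_j|t_j|\le\eps .
\]
The degree of a trigonometric polynomial is the largest value of $|k|$ among its frequencies. When $\alpha$ and $\om$ are fixed we write $\om_y=T_\alpha^y\om$.

\begin{lemma}\label{lem:thin}
Fix $\alpha$ and $\om$, and let $\cC$ be $\eps$-thin along $f_1,\dots,f_K$. Then
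\[
\mu\{\theta: V|_\Lambda\in\cC\}\le(W\eps)^K
\]
in each of the following cases.
\begin{enumerate}[\rm (A)]
\item \LVB\ holds, $\Lambda\subset\Bl_R(0)$ with $R\ge1$, the $f_j$ are indicators of distinct sites, and $W=C_0(2R)^{A'}$.
\item \RFS\ holds, $f_j(y)=P_j(\om_y)$ for real trigonometric polynomials $P_j$ of degree at most $N$ with $\|P_j\|_\infty\le M$, and $W=12KC_0M(2N+1)^\nu e^{N^s}$.
\end{enumerate}
\end{lemma}

All our polynomials are built from the following one, of degree $1$:
\begin{equation}\label{eq:Q}
Q(\xi)=\frac1\nu\sum_{i=1}^\nu\sin^2\pi\xi_i,\qquad \frac{\dist(\xi,0)^2}\nu\le Q(\xi)\le1 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:Wegner}]
Write $r=r_L$, $R=R_L$ and $\Lambda=\Bl_{2R}(0)$. We may assume that the $x_i$ are distinct. Fix the balls in condition (iii) for each of the $K$ quasimodes; there are at most $(3L)^{dJK}$ choices. Let $U\subset\Lambda$ be the union of all these balls, of which there are at most $J^2$. Let $\cC\subset\RR^\Lambda$ be the set of potentials $V$ for which $\Delta+gV$ has separated $(L,\delta)$-quasimodes with the given peaks, energies and balls. It is closed, by compactness.

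Take $V,V'\in\cC$, with operators $H,H'$ and quasimodes $\varphi_i,\varphi_i'$. Since $\Delta$ is symmetric,
\[
g\sum_y\big(V'(y)-V(y)\big)\varphi_i(y)\varphi_i'(y)=\langle\varphi_i,(H'-E_i)\varphi_i'\rangle-\langle(H-E_i)\varphi_i,\varphi_i'\rangle .
\]
The right side is at most $2\delta$ in modulus, and $g\ge1$. So if $V'=V+\sum_jt_jf_j$, then
\[
\Big|\sum_jF_{ij}t_j\Big|\le2\delta\ \text{ for all } i,\qquad\text{where } F_{ij}=\sum_yf_j(y)\varphi_i(y)\varphi_i'(y).
\]
We shall choose the $f_j$, independently of $V$ and $V'$, so that
\begin{equation}\label{eq:F}
\text{every entry of $F-\mathrm{Id}$ is at most $1/(2J)$ in modulus.}
\end{equation}
Then $\max|t_j|\le2\delta+\frac12\max|t_j|$, so that $\cC$ is $4\delta$-thin.

Under \LVB\ take $f_j=\one_{x_j}$. Then $F=\mathrm{Id}$, and Lemma~\ref{lem:thin}(A) applies with $\ln W=O(L^{\gamma/2})$.

Under \RFS\ put $\sigma=(2C_0)^{-1}(2r)^{-A}$ and
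\[
Y_j=\{y\in U\setminus\{x_j\}:\ \dist(\om_y,\om_{x_j})<\sigma\}.
\]
By \USR, the phases of two distinct sites in one ball of radius $r$ are at least $2\sigma$ apart. Each of the balls forming $U$ therefore contains at most one point of $Y_j$, and $\card Y_j\le J^2$. With $n=\lceil\nu r/\sigma^2\rceil$, define
\[
P_j(\xi)=\big(1-Q(\xi-\om_{x_j})\big)^n\prod_{y\in Y_j}\frac{Q(\xi-\om_y)}{Q(\om_{x_j}-\om_y)},\qquad f_j(y)=P_j(\om_y).
\]
The degree of $P_j$ is at most $N=n+J^2=O(r^{2A+1})$. By \eqref{eq:Q} and \USR, the product over $Y_j$ is bounded by
\[
M=\big(\nu C_0^2(4R)^{2A}\big)^{J^2}=e^{O(\sqrt r)} .
\]
This product vanishes at $\om_y$ for $y\in Y_j$. The first factor lies in $[0,1]$, and it is at most $e^{-n\sigma^2/\nu}\le e^{-r}$ when $\dist(\xi,\om_{x_j})\ge\sigma$. Thus
\[
f_j(x_j)=1,\qquad |f_j|\le Me^{-r}\ \text{ on } U\setminus\{x_j\},\qquad \|P_j\|_\infty\le M .
\]
In the sum defining $F_{ij}$, the term $y=x_j$ equals $1$ if $i=j$ and $0$ otherwise. The other sites of $U$ contribute at most $(3L)^dMe^{-r}$, by (i). The remaining sites contribute at most $Me^{-r}$, by (iii). This proves \eqref{eq:F}. Lemma~\ref{lem:thin}(B) applies with $\ln W=O(r^{(2A+1)s})=O(L^{1/6})$.

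In both cases, summing over the choices of the balls gives the bound
\[
(3L)^{dJK}(4W\delta)^K\le\big(e^{L^{1/4}}\delta\big)^K. \qedhere
\]
\end{proof}

\subsection{Collections of quasimodes}

No induction on scales is needed in this subsection.

\begin{lemma}\label{lem:net}
Let $L\ge L_*$, $0<\delta\le1$ and $\tau=(\delta e^{-L^{1/4}})^{1/\beta}$. There is a set $\cE(L,\delta)\subset\RR$ of at most $e^{L^{1/4}}/\delta$ points with the following property. Let $\theta\in\Theta_0$, and let $\varphi$ be an $(L,\delta)$-quasimode for the parameters $(\alpha,\om,g)$, with energy $E$ and peak in $\Bl_{R_L}(0)$. Let $(\alpha',\om',g')\in\cA\times\Omega\times[G,2G]$ be within $\tau$ of $(\alpha,\om,g)$ in each component. Then $\varphi$ is an $(L,3\delta)$-quasimode for $(\alpha',\om',g')$, with a point of $\cE(L,\delta)$ nearest to $E$ as its energy.
\end{lemma}

\begin{proof}
Evaluating $(H-E)\varphi$ at the peak gives $|E|\le2GL_*+2d+1$. Let $\cE(L,\delta)$ consist of the integer multiples of $(3L)^{-d}\delta$ in this range. Since $\|\varphi\|_1\le(3L)^d$, rounding $E$ increases the norm in (ii) by at most $\delta$. By \DIV, the change of parameters moves $gV$ on $\Bl_{2R_L}(0)$ by at most
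\[
\tau L_*+2GL_*\big(2C_0(1+2R_L)^A\tau\big)^\beta\le(3L)^{-d}e^{L^{1/4}}\tau^\beta=(3L)^{-d}\delta .
\]
This adds at most $\delta$ more.
\end{proof}

Denote by $\tau_L$ the value of $\tau$ for $\delta=\delta_L$. Then $\tau_L\ge\delta_L^{2/\beta}$.

\begin{lemma}\label{lem:pairs}
Let $L\ge L_*$. Outside an event of measure at most $\delta_L$, every $\theta\in\Theta_0$ has the following property. For no $(\alpha,\om,g)\in\cA\times\Omega\times[G,2G]$ does $H$ have $J$ separated $(L,\delta_L)$-quasimodes whose peaks lie in one ball of radius $R_L$ and whose energies satisfy
\[
E_1=E_2,\quad E_3=E_4,\quad\dots,\quad E_{J-1}=E_J .
\]
\end{lemma}

\begin{proof}
Replacing $\om$ by $T_\alpha^u\om$, we may assume that the ball is centered at $0$. The set $\cA\times\Omega\times[G,2G]$ contains a $\tau_L$-net with $O(G\tau_L^{-\nu-\nu'-1})$ points, hence with at most $\delta_L^{-D}$ points. By Lemma~\ref{lem:net}, a forbidden family gives separated $(L,3\delta_L)$-quasimodes at a point of the net, with paired energies in $\cE(L,\delta_L)$. Sum the bound of Lemma~\ref{lem:Wegner} over the net, the peaks and the $J/2$ energies. Since $J/2-D\ge2$, the result is at most
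\[
\delta_L^{-D}(3R_L)^{dJ}\big(e^{L^{1/4}}/\delta_L\big)^{J/2}\big(3e^{L^{1/4}}\delta_L\big)^J=\delta_L^{J/2-D}e^{O(L^{1/4})}\le\delta_L . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:tunnel}
If $\theta$ has the property stated in Lemma~\ref{lem:pairs}, then $\PP(\cT_L)\le R_L^{-1/2}$ for all $\alpha\in\cA$ and all $g\in[G,2G]$.
\end{lemma}

\begin{proof}
For $\om\in\Omega$ let $X(\om)=\{u\in\Bl_{R_L/2}(0):T_\alpha^u\om\in\cT_L\}$. For each $u\in X(\om)$, the operator with phase $\om$ has a separated pair of quasimodes with a common energy, supported in $\Bl_{3L}(u)\subset\Bl_{R_L}(0)$. If $X(\om)$ contained $J/2$ points at mutual distances greater than $6L$, these pairs would form a forbidden family. So $X(\om)$ is covered by fewer than $J/2$ balls of radius $6L$. Since $T_\alpha$ preserves $\PP$,
\[
\PP(\cT_L)\,\card\Bl_{R_L/2}(0)=\int_\Omega\card X(\om)\,d\PP(\om)\le J(18L)^d .
\]
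The claim follows, because $\card\Bl_{R_L/2}(0)\ge R_L/2$.
\end{proof}

\section{Multi-Scale Analysis with quasimodes}

\subsection{The initial scale}

\begin{lemma}\label{lem:initial}
Outside an event of measure at most $G^{-p-1}$, every $\theta\in\Theta_0$ has the following property. For all $\alpha$, $\om$ and $E'\in\RR$, any ball of radius $R_0$ contains fewer than $J$ sites $x$ with $|V(x)-E'|\le\delta_0$.
\end{lemma}

\begin{proof}
Again it suffices to consider the ball centered at $0$. The choice of $\eta$ gives $R_0^b=O(\delta_0^{-1/2})$. Suppose that $\theta\in\Theta_0$ and that there are $J$ such sites $x_1,\dots,x_J$. Then $|E'|\le L_*+1\le R_0$. Round $E'$ to a multiple of $\delta_0$, and move $(\alpha,\om)$ to a point of a $\delta_0^{2/\beta}$-net in $\cA\times\Omega$. By \DIV, the latter changes $V$ on $\Bl_{R_0}(0)$ by $O(R_0^{1+A}\delta_0^2)$, which is less than $\delta_0$. Hence
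\begin{equation}\label{eq:init}
|V(x_j)-E'|\le3\delta_0,\qquad 1\le j\le J,
\end{equation}
for one of $O(R_0^{1+dJ}\delta_0^{-D})$ fixed choices of $(\alpha,\om,E',x_1,\dots,x_J)$.

Fix such a choice and let $\Lambda=\{x_1,\dots,x_J\}$. The cube in $\RR^\Lambda$ defined by \eqref{eq:init} is $6\delta_0$-thin along the indicators $\one_{x_j}$. On $\Lambda$ we have $\one_{x_j}(y)=P_j(\om_y)$, where
\[
P_j(\xi)=\prod_{i\ne j}\frac{Q(\xi-\om_{x_i})}{Q(\om_{x_j}-\om_{x_i})},\qquad \deg P_j\le J,\qquad\|P_j\|_\infty=O(R_0^{2AJ}).
\]
So in both cases Lemma~\ref{lem:thin} applies with $W=O(R_0^{A'+2AJ})$. The total measure is $O(R_0^b\delta_0^{J-D})$, which is at most $\delta_0^{J-D-1}\le G^{-p-1}$.
\end{proof}

Let $\Theta(G)$ be obtained from $\Theta_0$ by removing the event of Lemma~\ref{lem:initial} and the events of Lemma~\ref{lem:pairs} for all $L\ge L_*$. Then
\begin{equation}\label{eq:ThetaG}
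\mu\big(\Theta\setminus\Theta(G)\big)\le2G^{-p-1}+\sum_{L\ge L_*}\delta_L\le3G^{-p-1}.
\end{equation}
From now on $\theta\in\Theta(G)$ is fixed, and no further hulls are excluded in this section.

\subsection{Singular sites}

Put
\[
m_0=m\Big(1+\frac3{\ln L_*}\Big),\qquad m_L=m\Big(1+\frac1{\ln L}\Big)\quad(L\ge L_*).
\]

\begin{definition}\label{def:NS}
Let $L$ be a scale. A site $u$ is \emph{$(L,E)$-non-singular} if every real function $\psi$ with $H\psi=E\psi$ on $\Bl_L(u)$ satisfies
\[
|\psi(u)|\le e^{-m_L(L+1)}\max_{\Bl_{L+1}(u)}|\psi| .
\]
Otherwise $u$ is \emph{$(L,E)$-singular}.
\end{definition}

The statement to be proved by induction is the following.

\smallskip\noindent
\Sparse{L}: \emph{For all $\alpha\in\cA$, $\om\in\Omega$, $g\in[G,2G]$ and $E\in\RR$, no ball of radius $R_L/2$ contains $J$ sites which are $(L,E)$-singular and lie at mutual distances greater than $2L$.}

\smallskip
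The analogous statement in \cite{C12} concerns balls of radius $L^4$. It is suggested there that a sub-exponential or exponential radius should be possible.

\begin{lemma}\label{lem:sparse0}
\Sparse{0} holds.
\end{lemma}

\begin{proof}
If $|V(u)-E/g|>\delta_0$, the equation at $u$ gives $|\psi(u)|\le2dG^{-1+\kappa/2}\max_{\Bl_1(u)}|\psi|$. Since $m_0=(1-\kappa)\ln G+O(1)$, the site $u$ is then $(0,E)$-non-singular. Now apply Lemma~\ref{lem:initial} with $E'=E/g$.
\end{proof}

To each $L\ge L_*$ we assign a smaller scale $\ell=\ell(L)$. It is $\lfloor r_L/10\rfloor$ if this number is at least $L_*$, and $0$ otherwise. In both cases
\begin{equation}\label{eq:ell}
10\ell\le r_L\le L^{1/3},\qquad L\le R_\ell/2,\qquad m\Big(1+\frac3{\ln L}\Big)\le m_\ell\le2m .
\end{equation}
For the middle inequality, note that $L<(10L_*)^{1/\gamma}$ if $\ell=0$, and $L<(10\ell+10)^{1/\gamma}$ if $\ell\ge L_*$.

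The next lemma says that a solution which grows slowly away from some point can be cut down to a quasimode.

\begin{lemma}\label{lem:cut}
Let $L\ge L_*$ and $\ell=\ell(L)$, and assume \Sparse{\ell}. Let
\[
S\ge1,\qquad 0\le\lambda\le m_\ell-\frac mS,\qquad h_0\ge L^{1/2},\qquad \rho:=2h_0(12S)^{2J}\le\frac L2 .
\]
Suppose that $\psi$ is real, $\psi(x)\ne0$, and for all $y\in\Bl_\rho(x)$
\begin{equation}\label{eq:growth}
(H\psi)(y)=E\psi(y),\qquad|\psi(y)|\le e^{\lambda|y-x|}|\psi(x)| .
\end{equation}
Then $H$ has an $(L,e^{-mh_0})$-quasimode with energy $E$ supported in $\Bl_\rho(x)$.
\end{lemma}

\begin{proof}
Normalize $\psi(x)=1$. In this proof ``singular'' means $(\ell,E)$-singular. Choose a maximal family $\{u_i\}$ of singular sites in $\Bl_\rho(x)$ at mutual distances greater than $2\ell$. By \Sparse{\ell} and \eqref{eq:ell} it has fewer than $J$ members. The balls $\Bl_{2\ell}(u_i)$ cover all singular sites of $\Bl_\rho(x)$.

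Put $h_j=h_0(12S)^j$. The $2J$ annuli $h_j<|y-x|\le h_{j+1}$, $0\le j<2J$, have width greater than $4\ell$, so each ball $\Bl_{2\ell}(u_i)$ meets at most two of them. Hence one annulus
\[
\cG=\{y:\ h<|y-x|\le12Sh\},\qquad h\ge h_0,\quad 12Sh\le\rho/2,
\]
contains no singular site. We claim that
\begin{equation}\label{eq:dip}
|\psi(y)|\le e^{-2mh}\qquad\text{if } 4h\le|y-x|\le5h .
\end{equation}
Indeed, Lemma~\ref{lem:descent} of the Appendix gives $y'\in\Bl_\rho(x)\setminus\cG$ with
\[
|\psi(y)|\le\exp\big(-m_\ell|y-y'|+\lambda|y'-x|\big).
\]
If $|y'-x|\le h$, the exponent is at most $-3m_\ell h+\lambda h\le-2mh$. If $|y'-x|>12Sh$, it is at most
\[
5m_\ell h-(m_\ell-\lambda)|y'-x|\le10mh-12mh .
\]

Let $n=\lceil4h\rceil$, so that $n+\ell+1\le5h$. Let $x_*$ maximize $|\psi|$ on $\Bl_n(x)$. Then $|\psi(x_*)|\ge1$. We check that
\[
\varphi=\psi\,\one_{\Bl_n(x)}/\psi(x_*)
\]
is a quasimode with peak $x_*$.

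Condition (i) holds because $\Bl_n(x)\subset\Bl_\rho(x)\subset\Bl_L(x_*)$.

The function $(H-E)\varphi$ vanishes unless $|y-x|\in\{n,n+1\}$, and at those sites it is at most $2de^{-2mh}$ in modulus, by \eqref{eq:dip}. So $\|(H-E)\varphi\|_1\le2d(3L)^de^{-2mh}\le e^{-mh_0}$, which is (ii).

For (iii) we use the balls $\Bl_{r_L}(u_i)$, completed arbitrarily to $J$ balls. Let $y\in\Bl_n(x)$ lie outside them, so that $y$ is non-singular. Apply Lemma~\ref{lem:descent} to the set of non-singular sites of $\Bl_n(x)$. There are two possibilities for the resulting point $y'$. It may be a singular site of $\Bl_n(x)$; then $|y-y'|\ge r_L-2\ell\ge r_L/2$ and $|\psi(y')|\le|\psi(x_*)|$. Otherwise $n<|y'-x|\le n+\ell+1$, and \eqref{eq:dip} applies to $y'$. In both cases $|\varphi(y)|\le e^{-mr_L/2}\le e^{-2r_L}$. The sum over such $y$ is at most $(3L)^de^{-2r_L}\le e^{-r_L}$.
\end{proof}

We use Lemma~\ref{lem:cut} with two sets of parameters, both admissible by \eqref{eq:ell}. Put $c_*=24^{-2J}/10$.
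\begin{enumerate}[(I)]
\item $S=\ln L$, $\lambda=m(1+2/\ln L)$, $h_0=L^{1/2}$. Then $\rho\le L^{3/4}$, and the lemma gives an $(L,\delta_L)$-quasimode.
\item $S=2$, $\lambda=m/2$, $h_0=c_*L$. Then $\rho=L/5$, and the lemma gives an $(L,e^{-c_*mL})$-quasimode.
\end{enumerate}

\subsection{The inductive step}

\begin{lemma}\label{lem:induction}
For $L\ge L_*$, \Sparse{\ell(L)} implies \Sparse{L}.
\end{lemma}

\begin{proof}
Let $u$ be $(L,E)$-singular. There is a real solution $\psi$ on $\Bl_L(u)$ with $\max_{\Bl_{L+1}(u)}|\psi|=1$ and $|\psi(u)|>e^{-m_L(L+1)}$. Take the parameters (I), and let $x$ maximize $|\psi(y)|e^{-\lambda|y-u|}$ over $y\in\Bl_{L+1}(u)$. Then $e^{-\lambda|x-u|}\ge|\psi(u)|$, whence
\[
|x-u|<\frac{m_L}\lambda(L+1)=\Big(1-\frac1{2+\ln L}\Big)(L+1)\le L-L^{3/4}.
\]
So $\Bl_\rho(x)\subset\Bl_L(u)$. The maximality of $x$ and the triangle inequality give \eqref{eq:growth}. By Lemma~\ref{lem:cut}, there is an $(L,\delta_L)$-quasimode with energy $E$ supported in $\Bl_L(u)$.

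If \Sparse{L} failed, we would thus obtain $J$ quasimodes with the same energy, with disjoint supports, and with peaks in a ball of radius $R_L/2+L\le R_L$. This is impossible for $\theta\in\Theta(G)$.
\end{proof}

Since $\ell(L)<L$, Lemmas~\ref{lem:sparse0} and~\ref{lem:induction} show that \Sparse{L} holds at every scale. In particular, Lemma~\ref{lem:cut} is available for all $L\ge L_*$.

\subsection{Spectral localization: Proof of Theorem~\ref{thm:main}(A)}\label{ssec:SL}

Set
\[
\Theta_\infty(G)=\bigcap_{i\ge0}\Theta(2^iG).
\]
By \eqref{eq:ThetaG}, its complement has measure at most $4G^{-p-1}\le G^{-p}$. Every $g\ge G$ lies in some interval $[2^iG,2^{i+1}G]$. It therefore suffices to prove Theorems~\ref{thm:main} and~\ref{thm:fixed} for $\theta\in\Theta(G)$ and $g\in[G,2G]$. For these $g$ we have $m\ge(1-\kappa)\ln g$.

Let $\psi\not\equiv0$ be a real, polynomially bounded solution of $H\psi=E\psi$ on $\ZZ^d$, and let $\lambda>0$. Call $x$ a \emph{$\lambda$-anchor} of $\psi$ if $|\psi(y)|\le e^{\lambda|y-x|}|\psi(x)|$ for all $y$. For any site $z$, the function $y\mapsto|\psi(y)|e^{-\lambda|y-z|}$ attains its maximum at some point $\hat z$. This point is a $\lambda$-anchor, and
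\begin{equation}\label{eq:anchor}
|\psi(z)|\le e^{-\lambda|z-\hat z|}\,|\psi(\hat z)| .
\end{equation}
Put $\cT_L'=\cT(L,e^{-c_*mL})$, and note that $\cT_L'\subset\cT_L$.

\begin{lemma}\label{lem:anchors}
Let $L\ge L_*$, and let $x,x'\in\Bl_{3L/2}(0)$ with $|x-x'|\ge L/2$. If $x$ and $x'$ are $m$-anchors of $\psi$, then $\om\in\cT_L$. If they are $(m/2)$-anchors, then $\om\in\cT_L'$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cut} at $x$ and at $x'$, with the parameters (I) or (II) respectively. As $\rho\le L/5$, the two quasimodes have disjoint supports contained in $\Bl_{2L}(0)$.
\end{proof}

By Lemma~\ref{lem:tunnel} and the Borel--Cantelli lemma, $\PP(\limsup_L\cT_L)=0$. We prove the conclusion of (A) for every
\begin{equation}\label{eq:goodphase}
\om\notin\limsup_{L\to\infty}\cT_L .
\end{equation}

\emph{Decay.} A solution $\psi$ as above has only finitely many $m$-anchors. Otherwise we could fix one anchor $x$, let a second anchor $x'$ tend to infinity, and apply Lemma~\ref{lem:anchors} with $L=|x'|$, contradicting \eqref{eq:goodphase}. By \eqref{eq:anchor} it follows that $|\psi(z)|\le C_\psi e^{-m|z|}$. Taking real and imaginary parts, we get the same bound for complex solutions, and in particular for all eigenfunctions.

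\emph{Pure point spectrum.} The Schnol--Berezanskii theorem \cite[Section~7]{Kirsch} states that the spectral measures of $H$ are carried by the set of $E$ for which $H\psi=E\psi$ has a non-zero polynomially bounded solution. We have just seen that every such $E$ is an eigenvalue.

\emph{Simplicity.} Suppose that $\chi_1,\chi_2$ are linearly independent real eigenfunctions with the same eigenvalue. The function $\Phi(x,y)=\chi_1(x)\chi_2(y)-\chi_1(y)\chi_2(x)$ is not identically zero and tends to zero at infinity. Let $(x_1,x_2)$ maximize $|\Phi|$, and put
\[
\psi_1=\frac{\Phi(\cdot,x_2)}{\Phi(x_1,x_2)},\qquad\psi_2=\frac{\Phi(x_1,\cdot)}{\Phi(x_1,x_2)} .
\]
These eigenfunctions satisfy $\psi_i(x_i)=\|\psi_i\|_\infty=1$ and $\psi_1(x_2)=\psi_2(x_1)=0$, and they decay at the rate $m\ge4$. Hence, for all large $L$, the functions $\psi_i\one_{\Bl_L(x_i)}$ are separated $(L,\delta_L)$-quasimodes; in (iii) one uses the ball $\Bl_{r_L}(x_i)$. So $\om\in\cT_L$ for all large $L$, contradicting \eqref{eq:goodphase}. \qed

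\subsection{Dynamical localization: Proof of Theorem~\ref{thm:main}(B)}

Since $T_\alpha$ preserves $\PP$, we may take $x=0$. Let $n=|y|\ge L_*$. Consider a phase that satisfies \eqref{eq:goodphase} and lies in no $\cT_L'$ with $L\ge n$. Let $\{\psi_j\}$ be a real orthonormal eigenbasis of $H$. Then
\begin{equation}\label{eq:product}
|\psi_j(0)\psi_j(z)|\le e^{-m|z|/8}\qquad\text{for all $j$ and all } |z|\ge n .
\end{equation}
Indeed, otherwise both factors exceed $e^{-mL/8}$, where $L=|z|$. By \eqref{eq:anchor} with $\lambda=m/2$, there are $(m/2)$-anchors within $L/4$ of $0$ and within $L/4$ of $z$. Lemma~\ref{lem:anchors} then gives $\om\in\cT_L'$, contrary to our assumption.

Let $n_j$ be the least integer $k\ge n$ with $\sum_{|z|\le k}\psi_j(z)^2\ge\frac12$. Since $\sum_j\psi_j(z)^2=1$ for each $z$, at most $2(3k)^d$ indices have $n_j=k$. If $n_j=k>n$, then $\sum_{|z|\ge k}\psi_j(z)^2>\frac12$, and \eqref{eq:product} gives
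\[
\psi_j(0)^2\le2\sum_{|z|\ge k}e^{-m|z|/4}\le e^{-mk/5}.
\]
If $n_j=n$, we use \eqref{eq:product} with $z=y$. In both cases $|\psi_j(0)\psi_j(y)|\le e^{-mn_j/10}$. Therefore
\[
\sup_t\big|\langle\one_0,e^{-itH}\one_y\rangle\big|\le\sum_j|\psi_j(0)\psi_j(y)|\le\sum_{k\ge n}2(3k)^de^{-mk/10}\le e^{-mn/11}.
\]
For the remaining phases the left side is at most $1$. Thus
\begin{equation}\label{eq:K}
\mathcal K(0,y)\le e^{-mn/11}+\sum_{L\ge n}\PP(\cT_L'),\qquad n=|y|\ge L_* .
\end{equation}
By Lemma~\ref{lem:tunnel}, $\PP(\cT'_L)\le\exp(-\frac12L^{\gamma/2})$, so the right side is at most $\exp(-n^{\gamma/3})$. Finally, $\gamma/3=\zeta$ and $L_*\le g$. \qed

\section{Examples of admissible ensembles}\label{sec:examples}

\subsection{Analytic hulls: Proof of Corollary~\ref{cor:analytic}}

On any complex strip, the series in \eqref{eq:RFS} converges uniformly and its sum is $O(\eps)$, uniformly in $\theta$. So \HOL\ holds with $\beta=1$, and \RFS\ holds with $s=2$.

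Fix $d$ and integer Diophantine constants, and let $\cA$ be the set of all frequencies with these constants. For rotations, \USR\ is the Diophantine condition and \DIV\ is immediate. For skew shifts, \USR\ follows by looking at the first coordinate. The map $(\alpha,\om)\mapsto(\alpha,T_\alpha\om)$ is a unipotent automorphism of $\TT^{\nu+1}$, so its $x$-th power has entries $O((1+|x|)^\nu)$. This gives \DIV, after enlarging $A$ and $C_0$.

By Theorem~\ref{thm:main}, the union of the sets $\Theta_\infty(G)$ over large integers $G$ has full measure. It remains to intersect these unions over the countably many choices of $d$, of the type of dynamics and of the Diophantine constants. \qed

\subsection{The ensembles of \cite{C12} and \cite{CS}}

The ensembles of \cite{C12} satisfy \LVB\ and have uniformly bounded $C^1$-norms, so \HOL\ holds with $\beta=1$. Theorem~\ref{thm:main}, with $\cA$ a single point, therefore applies under the hypotheses of \cite[Theorem~1]{C12}. For the ``randelette'' expansions constructed there, the verification of \LVB\ uses the dynamics only through the constants in \USR. For them $\cA$ may be a whole Diophantine class.

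The Gaussian hulls of \cite[Theorem~1]{CS} satisfy \RFS\ with $s=1$ and $w=0$. They are almost surely H\"older continuous, and Fernique's theorem gives the moments required in \HOL.

\section{Sharper bounds at a fixed frequency and coupling}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Fix $\alpha$ and $g\in[G,2G]$. For $L\ge L_*$, $0<\delta\le1$ and $\om\in\Omega$, let $\mathcal R(L,\delta,\om)\subset\Theta$ be the event that $H$ has two separated $(L,3\delta)$-quasimodes with peaks in $\Bl_{2L}(0)$ and a common energy in $\cE(L,\delta)$. By Lemma~\ref{lem:Wegner} with $K=2$,
\begin{equation}\label{eq:R}
\mu\big(\mathcal R(L,\delta,\om)\big)\le(6L)^{2d}\,\frac{e^{L^{1/4}}}\delta\,\big(3e^{L^{1/4}}\delta\big)^2\le e^{4L^{1/4}}\delta .
\end{equation}

\textbf{(A)} Take a $\tau_L$-net of $O(\tau_L^{-\nu})$ points in $\Omega$. Let $N_L(\theta)$ be the number of its points $\om'$ with $\theta\in\mathcal R(L,\delta_L,\om')$. By Lemma~\ref{lem:net}, for $\theta\in\Theta_0$ the set $\cT_L$ is covered by $N_L(\theta)$ balls of radius $\tau_L$. By \eqref{eq:R} and the definition of $\tau_L$,
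\[
\int N_L\,d\mu=O\big(e^{5L^{1/4}}\tau_L^{\beta-\nu}\big).
\]
Recall that $\tau_L\le e^{-L^{1/2}}$. Hence, almost surely, $\sum_LN_L\tau_L^\sigma<\infty$ for every rational $\sigma>\nu-\beta$. For such $\theta\in\Theta(G)$, the set $\limsup_L\cT_L$ has Hausdorff dimension at most $\nu-\beta$. Outside this set the conclusion of Theorem~\ref{thm:main}(A) was proved in Section~\ref{ssec:SL}.

\textbf{(B)} Take $\delta=e^{-c_*mL}$. If $\theta\in\Theta_0$ and $\om\in\cT_L'$, then $\theta\in\mathcal R(L,\delta,\om)$ by Lemma~\ref{lem:net}. By \eqref{eq:R} and Fubini's theorem,
\[
\int_{\Theta_0}\sum_{L\ge L_*}e^{c_*mL/2}\,\PP(\cT_L')\,d\mu<\infty .
\]
So $\PP(\cT_L')\le C(\theta,\alpha,g)e^{-c_*mL/2}$ for almost every $\theta\in\Theta(G)$ and all $L\ge L_*$. Inserting this in \eqref{eq:K} proves the assertion with $c=(1-\kappa)c_*/2$. Distances below $L_*$ are absorbed in the constant.
\end{proof}

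\appendix
\section{Two auxiliary facts}

\subsection{Proof of Lemma~\ref{lem:thin}}

\textbf{(A)} Let $f_j=\one_{x_j}$. Apply \LVB\ at the phase $\om_{x_j}$ with $L=2R$, and average over the values that are not needed. This shows that the conditional density of $V(x_j)$, given any family of other values in $\Lambda$, is at most $W$. By successive conditioning, the joint conditional density of $V(x_1),\dots,V(x_K)$, given the remaining values in $\Lambda$, is at most $W^K$. Each corresponding section of $\cC$ lies in a cube of side $\eps$, and the bound follows.

\textbf{(B)} Condition on the coefficients with $|k|>N$, and let $X$ be the vector of the other coefficients. Then $V|_\Lambda$ is an affine function of $X$. Let $\cD$ be the preimage of $\cC$. Write $P_j(\xi)=\sum_{|k|\le N}c_{jk}e^{2\pi ik\cdot\xi}$, where $|c_{jk}|\le M$. Let $z_j$ be the vector whose $\theta_k$-entry is $\operatorname{Re}c_{jk}/a_k$ and whose $\theta_k'$-entry is $-\operatorname{Im}c_{jk}/a_k$. Adding $z_j$ to $X$ adds $f_j$ to $V|_\Lambda$, so $\cD$ is $\eps$-thin along $z_1,\dots,z_K$. Moreover,
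\[
\|z_j\|_1\le2C_0M(2N+1)^\nu e^{N^s}=\frac W{6K}.
\]

\emph{Gaussian coefficients.} We may assume that $\cD\ne\varnothing$. Thinness then forces the $z_j$ to be linearly independent. Condition on the component of $X$ orthogonal to their span. The other component is a standard Gaussian vector in a $K$-dimensional space, and its density is at most $1$. The section of $\cD$ has Euclidean diameter at most $W\eps/6$, so its measure is at most $(W\eps)^K$.

\emph{Uniform coefficients.} Replace $\cD$ by its intersection with the cube in which $X$ is distributed. Consider the translates
\[
\cD+\sum_jt_jz_j,\qquad t\in(2\eps\ZZ)^K\cap[0,6/W]^K .
\]
By thinness they are pairwise disjoint, and there are at least $(3/(W\eps))^K$ of them. They lie in the box $\prod_l[-1-q_l,1+q_l]$, where $q_l=(6/W)\sum_j|z_{j,l}|$. Since $\sum_lq_l\le1$, the volume of this box is at most $e$ times that of the cube. Hence the probability of $\cD$ is at most $e(W\eps/3)^K\le(W\eps)^K$. \qed

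\subsection{Descent through non-singular sites}

The following is the usual iteration of the Multi-Scale Analysis; cf.\ \cite{DK} and the ``radial descent'' bounds of \cite{C12}.

\begin{lemma}\label{lem:descent}
Let $\cG$ be a finite set of $(\ell,E)$-non-singular sites. Let $\psi$ be real and satisfy $H\psi=E\psi$ at all sites within distance $\ell$ of $\cG$. Then for each $y\in\cG$ there is $y'\notin\cG$, within distance $\ell+1$ of $\cG$, such that
\[
|\psi(y)|\le e^{-m_\ell|y-y'|}\,|\psi(y')| .
\]
\end{lemma}

\begin{proof}
We may assume that $\psi(y)\ne0$. Put $y_0=y$. As long as $y_i\in\cG$, Definition~\ref{def:NS} gives $y_{i+1}\in\Bl_{\ell+1}(y_i)$ with $|\psi(y_i)|\le e^{-m_\ell(\ell+1)}|\psi(y_{i+1})|$. The values $|\psi(y_i)|$ increase strictly, so the sequence leaves $\cG$ after some number $n$ of steps. Take $y'=y_n$ and note that $|y-y'|\le n(\ell+1)$.
\end{proof}

\end{document}
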